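\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\oh}{\mathcal{O}}
\newcommand{\toh}{\widetilde{\mathcal{O}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fC}{\mathfrak{C}}
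\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\PT}{\mathsf{PT}}
\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\dft}{def}

\begin{document}

\title[Castelnuovo bound for Calabi--Yau 3-folds]{Castelnuovo bound for all Calabi--Yau 3-folds of Picard rank one}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14N35 (Primary); 14J32, 14H50, 14F08 (Secondary)}
\keywords{Castelnuovo bound, Gopakumar--Vafa invariants, Calabi--Yau 3-folds, Frobenius morphism.}

\begin{abstract}
We prove the Castelnuovo bound conjecture. On every Calabi--Yau 3-fold of Picard rank one and degree $n$, every one-dimensional closed subscheme of degree $d$ has genus at most $\frac{d^2}{2n}+\frac d2+1$, and the Gopakumar--Vafa invariants of degree $d$ vanish above this genus. There is no error term and no restriction on $d$. The Bayer--Macr\`i--Toda inequality is used only on $\PP^3$.
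\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background}

The Gromov--Witten invariants $N_{g,\beta}$ of a Calabi--Yau 3-fold $X$ are equivalent to its Gopakumar--Vafa (GV) invariants $n_g^\beta$, which are defined by
\[
\sum_{\beta\neq0}\sum_{g\geq0}N_{g,\beta}\lambda^{2g-2}t^\beta
=\sum_{\beta\neq0}\sum_{g\geq0}\sum_{r\geq1}\frac{n_g^\beta}{r}\Big(2\sin\frac{r\lambda}{2}\Big)^{2g-2}t^{r\beta}.
\]
For fixed $\beta$, only finitely many $n_g^\beta$ are non-zero \cite{DIW}. Higher genus computations need an explicit threshold, because each known vanishing is a boundary condition for the holomorphic anomaly equation \cite{KKV,HKQ}.

Suppose that $X$ has Picard rank one. Let $H$ be the ample generator of its N\'eron--Severi group modulo torsion, and call $n:=H^3$ the degree of $X$. The expected threshold is the following. Part (i) is \cite[Conjecture 1.1]{LLPZ} and part (ii) is \cite[Conjecture 1.1]{Liu}.

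\begin{conjecture}[Castelnuovo bound]\label{conj}
Let $X$ be a Calabi--Yau 3-fold of Picard rank one and degree $n$, and put $B(d):=\frac{1}{2n}d^2+\frac12d+1$.
\begin{enumerate}[(i)]
\item A one-dimensional closed subscheme of $X$ of degree $d$ has genus at most $B(d)$.
\item The GV-invariants of $X$ of degree $d$ vanish in genus $g>B(d)$.
\end{enumerate}
\end{conjecture}

Liu and Ruan \cite{LR} proved this for quintic 3-folds. By their work and that of Alexandrov, Feyzbakhsh, Klemm, Pioline and Schimannek \cite{AFKPS}, it holds whenever $X$ satisfies the conjectural inequality of Bayer--Macr\`i--Toda (BMT) \cite{BMT,BMS}; see also \cite{MS}.

Without that hypothesis, Liu \cite{Liu} obtained the right quadratic term for $d\gg0$, with a larger linear term. Di Gennaro, Rapagnetta and Sabatino improved the linear term \cite{DRS1}, and proved the conjecture for complete intersections in projective space when $d\gg n$ \cite{DRS2}. The closest result to ours is due to Li, Liu, Perry and Zhao \cite{LLPZ}. For every $X$ and every $d$ they show
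\[
g\leq B(d)+660\,m^{8/3}n,
\]
where $mH$ is very ample.

\subsection{The main theorems}

We prove both parts of Conjecture \ref{conj}.

\begin{theorem}\label{thm_GV}
Let $X$ be any Calabi--Yau 3-fold of Picard rank one and degree $n$, and let $\beta$ be a class of degree $d=H\cdot\beta\geq1$. Then $n_g^\beta=0$ whenever
\[
g>\frac{1}{2n}d^2+\frac12d+1.
\]
\end{theorem}

For a quintic 3-fold, this is the main theorem of \cite{LR}. It follows from the geometric statement.

\begin{theorem}\label{thm_genus}
Let $X$ be any Calabi--Yau 3-fold of Picard rank one and degree $n$. Every one-dimensional closed subscheme $C\subset X$ of degree $d$ and genus $g$ satisfies
\[
g\leq\frac{1}{2n}d^2+\frac12d+1.
\]
\end{theorem}

We do not assume that $X$ is simply connected or general in moduli, and we assume nothing about the linear system $|H|$.

\begin{remark}
On every $X$, equality is attained in each degree $d=mn$ with $m\geq2$. Indeed, Riemann--Roch and Kodaira vanishing give a divisor $S\in|H|$ and a member of $|mH|$ not containing $S$, and their intersection has $2g-2=(m+1)mn$. We do not address the corrections depending on $d$ modulo $n$ that are conjectured in \cite{Liu} for complete intersections.
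\end{remark}

\subsection{Method}

Suppose that $C$ is the zero locus of a section of a rank two bundle, and that its genus is large. Then the bundle is unstable, and Reider's method \cite{Reider} produces a divisor containing most of $C$. We first prove an asymptotic version of this statement for arbitrary curves, uniformly in the characteristic (Theorem \ref{thm_reider}). The proof pushes ideal sheaves forward to $\PP^3$ and removes surfaces from the curve one at a time. Removing surfaces is the induction of \cite{LR}, and the use of $\PP^3$ is inspired by \cite{Liu}, where the curve itself is projected. Asymptotic inequalities for general tilt-semistable objects are proved in \cite{Rek,LLPZ}.

We then reduce a minimal counterexample $C$ modulo a large prime $p$ and apply Theorem \ref{thm_reider} to its Frobenius pull-back. Amplifying an asymptotic inequality in this way goes back to Gieseker \cite{Gie}, and is also the strategy of \cite{LLPZ}. Here it yields a divisor $D$ whose multiplicities are smaller than $p$. The ideal $I_C^{[p]}$ is stable under derivations, and this forces the support of $D$ to be very singular along $C$.

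It remains to control such singular surfaces, which can be done in characteristic zero. A local estimate suffices unless the surface is numerically equivalent to $H$. In that case the normalization is ruled. We restrict its geometry by the double point formula, Hodge theory and the Bogomolov inequality for logarithmic vector fields (Proposition \ref{prop_sections}). We conclude by multiplying sections of the ideal of $C$ on the surface with sections of its dual. Hopf's lemma is used in a similar way on a linear curve section in \cite{DRS2}.

\subsection{Plan of the paper}

Section \ref{sec_stab} sets up tilt-stability on $\PP^3$ and the reductions of $X$. Section \ref{sec_walls} proves the asymptotic Reider theorem. Singular surfaces in $X$ are studied in Section \ref{sec_surf}. Theorem \ref{thm_genus} is proved in Section \ref{sec_bound}, and Theorem \ref{thm_GV} in Section \ref{sec_GV}.

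\subsection*{Notation and conventions}

A Calabi--Yau 3-fold is a smooth complex projective 3-fold $X$ with $\omega_X\cong\oh_X$ and $\rH^1(\oh_X)=0$. We fix one of Picard rank one, so that $b_2(X)=1$. By Yau's theorem \cite{Yau}, $T_X$ is polystable and $c_2H:=c_2(X)\cdot H\geq0$. In fact $T_X$ is stable, since a parallel splitting would give two independent parallel $(1,1)$-forms. We put
\[
h:=\chi(\oh_X(H))=\frac{2n+c_2H}{12}\geq\frac n6 .
\]
For a divisor $D$, the integer $k(D)$ is defined by $D\equiv k(D)H$.

A \emph{curve} is a one-dimensional Cohen--Macaulay closed subscheme, or the empty scheme. For a subscheme $Z$ of dimension at most one, we write
\[
d(Z):=H\cdot Z,\qquad e(Z):=-2\chi(\oh_Z)=2g(Z)-2=2\ch_3(I_Z).
\]
Removing isolated and embedded points does not decrease $e$. So Theorem \ref{thm_genus} says that $e\leq d+d^2/n$ for all curves.

\section{Stability conditions}\label{sec_stab}

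\subsection{Reductions modulo $p$}\label{sec_red}

Choose $l$ with $lH$ very ample, and a finite morphism $\pi\colon X\to\PP^3$ with $\pi^*\oh(1)=\oh_X(lH)$. It is flat, and $\cE:=\pi_*\oh_X$ is a vector bundle of rank $l^3n$. Choose positive integers $c,c',c_0$ and an exact sequence
\begin{equation}\label{eq_res}
0\to\cK\to\oh_{\PP^3}^{\oplus M}\to\cE(c)\to0
\end{equation}
such that $\cK(c')$ and $T_X(c_0H)$ are globally generated.

These data, with the properties just listed and a trivialization of $\omega_X$, extend to a smooth projective model of $X$ over a finitely generated subring $\Lambda\subset\CC$ containing $1/n$. A \emph{reduction} of $X$ is a geometric fibre over a closed point of $\operatorname{Spec}\Lambda$. Reductions exist in all large characteristics $p$, and this remains true when $\Lambda$ is enlarged.

A reduction has $b_2=1$. If $H\equiv mH'$ on it, then $m^3\mid n$, so $m$ is prime to $p$. Since $H$ is primitive in $\rH^2(X,\ZZ)$ modulo torsion, smooth proper base change gives $m=1$. Hence $k(D)$ is an integer on every reduction too.

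\subsection{Tilt-stability}

We rescale the usual notions on $\PP^3$ to match $X$. For $E\in\mathrm{D}^b(\PP^3)$ and a sheaf $G$ on $X$ or on a reduction, set
\[
v_i(E):=\frac{l^i\ch_i(E)}{l^3n},\qquad v_i(G):=\frac{H^{3-i}\ch_i(G)}{n}.
\]
Put $v:=\sum v_iz^i\in\QQ[z]/(z^4)$ and $v^b:=\exp(-bz)v$. Grothendieck--Riemann--Roch gives
\begin{equation}\label{eq_GRR}
v(\pi_*G)=v(G)\,v(\cE),\qquad v_0(\cE)=1.
\end{equation}
The slope of a sheaf on $\PP^3$ is $\mu=v_1/v_0$, so $\mu(\oh(1))=l$. We write $\mu^\pm$ for the extreme Harder--Narasimhan slopes.

For $b\in\ZZ$, let $\cA^b$ be the heart generated by the sheaves with $\mu^->b$ and the shifts $F[1]$ of sheaves with $\mu^+(F)\leq b$. For $a>0$, tilt-stability on $\cA^b$ is defined by the slope
\[
\mu_{a,b}:=\frac{v_2^b-\frac12a^2v_0}{v_1^b},
\]
which is $+\infty$ when $v_1^b=0$. Put $\Delta:=v_1^2-2v_0v_2=(v_1^b)^2-2v_0v_2^b$.

\begin{theorem}[\cite{BMT,Mac,BMS}]\label{thm_BMT}
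On $\PP^3$ over an algebraically closed field, Harder--Narasimhan filtrations for $\mu_{a,b}$ exist. Slope-semistable torsion-free sheaves and tilt-semistable objects satisfy $\Delta\geq0$. Tilt-semistable objects also satisfy
\[
a^2\Delta+4(v_2^b)^2-6v_1^bv_3^b\geq0.
\]
\end{theorem}

For the validity of this theorem in every characteristic, see \cite[Section 2]{MS}.

\section{Walls and residual curves}\label{sec_walls}

In this section we work on $X$ or on any of its reductions. All constants are independent of the reduction.

\subsection{Residual curves}

Let $Z$ be a curve and $D$ an effective divisor with local equation $f_D$. The residual scheme $Z:D$ is defined by the ideal $(I_Z:f_D)$. The exact sequence
\[
0\to\oh_{Z:D}(-D)\to\oh_Z\to\oh_{Z\cap D}\to0
\]
shows that it is a curve. Let $Z_D$ be the largest curve in $Z\cap D$. Then
\begin{equation}\label{eq_resid}
d(Z)=d(Z_D)+d(Z:D),\qquad e(Z)\leq e(Z_D)+e(Z:D)+2k(D)\,d(Z:D).
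\end{equation}
We have $(Z:D):D'=Z:(D+D')$ and $Z:D\subset Z$. Hence $d(Z_D)$ is subadditive in $D$.

For a curve $Z$ in a prime divisor $S$ with $k=k(S)$, define
\[
\dft_S(Z):=e(Z)-k\,d(Z)-\frac{d(Z)^2}{kn}.
\]

\begin{lemma}\label{lem_twist}
If $\dft_S(Z)>0$, there is a curve $Z'\subset S$ with $\dft_S(Z')=\dft_S(Z)$ and $d(Z')\leq k^2n$.
\end{lemma}

\begin{proof}
For a rank one Cohen--Macaulay sheaf $G$ on $S$, write $\chi(G(tH))=\frac{kn}{2}(t-t_G)^2+\chi_G$. Twisting by a line bundle from $X$ preserves $\chi_G$. The dual $G^D=\mathcal{H}om(G,\omega_S)$ has $\chi_{G^D}=\chi_G$ and $t_{G^D}=-t_G$. For $G=I_{Z/S}$, Riemann--Roch gives
\begin{equation}\label{eq_chiG}
t_G=\frac k2+\frac{d(Z)}{kn},\qquad \chi_G=\frac{k^3n+2k\,c_2H}{24}+\frac12\dft_S(Z).
\end{equation}
Let $G$ be a twist of $I_{Z/S}$ with $|t_G|\leq\frac12$. Since $\chi(G)\geq\chi_G>0$, either $\rH^2(G)$ or $\rH^2(G^D)=\rH^0(G)^\vee$ is non-zero. So $G$ or $G^D$ embeds in $\omega_S$, and equals $I_{Z'/S}\otimes\omega_S$ for a curve $Z'$. By \eqref{eq_chiG}, $Z'$ has the same defect as $Z$, and $\frac{d(Z')}{kn}-\frac k2\leq\frac12$.
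\end{proof}

\subsection{Neutral curves}

The following is a numerical variant of the neutral curves of \cite{LR}.

\begin{definition}
A curve $Z$ of degree $n\lambda^2$, where $\lambda\geq0$, is \emph{neutral} if $d(Z_D)\leq nk(D)(\lambda+l)$ for every prime divisor $D$. The same inequality then holds for every effective divisor.
\end{definition}

\begin{proposition}\label{prop_neutral}
For every $\epsilon>0$ there is a constant $C_\epsilon$ such that every neutral curve $Z$ of degree $n\lambda^2$ satisfies $e(Z)\leq(2+\epsilon)n\lambda^3+C_\epsilon$.
\end{proposition}

\begin{proof}
Projective curves of bounded degree have bounded genus, independently of the field. So we may assume that $\lambda$ is large. Fix a small $\eta>0$, on which the implied constants may depend. Set
\[
x_1:=\frac{\lambda}{1+\eta},\quad x_2:=2(1+\eta)\lambda,\quad b:=-\lceil2\lambda\rceil,\quad a^2:=-(b+x_1)(b+x_2).
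\]
Then $2\eta\lambda^2\leq a^2\leq4\eta\lambda^2$. We can write $\mu_{a,b}=\bar\mu+W/v_1^b$, where
\[
W:=v_2+\frac{x_1+x_2}{2}v_1+\lambda^2v_0,\qquad \bar\mu:=-b-\frac{x_1+x_2}{2}\leq\frac\lambda2+1.
\]

Let $E:=\pi_*I_Z$. It agrees with $\cE$ in codimension one, so $E\in\cA^b$. By \eqref{eq_GRR}, $W(E)=O(\lambda)$ and
\begin{equation}\label{eq_vE}
v_1^b(E)=2\lambda+O(1),\quad v_2^b(E)=\lambda^2+O(\lambda),\quad 6v_3^b(E)=\frac{3e(Z)}{n}-4\lambda^3+O(\lambda^2).
\end{equation}
Let $E_1,E_2,\dots$ be the Harder--Narasimhan factors of $E$, with tilt-slopes $\mu_1>\mu_2>\cdots$. The subobject $F:=E_1$ of $E$ is a torsion-free sheaf with $\mu^-(F)>b$. In particular all $\mu_i$ are finite.

\medskip
\noindent\textbf{Step 1.} We show that $\mu_1\leq\bar\mu+O(1)$.

Assume $\mu_1>\bar\mu$. The slope-semistable quotient $F''$ of $F$ of minimal slope is also a quotient in $\cA^b$. Hence
\[
0<W(F'')\leq\tfrac12v_0(F'')\big(\mu(F'')+x_1\big)\big(\mu(F'')+x_2\big),
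\]
which gives $\mu^-(F)>-x_1$. So $\lambda v_0(F)\leq v_1^b(F)\leq v_1^b(E)$, and $F$ has bounded rank.

The adjoint map $\pi^*F\to I_Z$ is non-zero. Its image is $I'=I_{Z'}(-D)$, where $D$ is effective, $\dim Z'\leq1$ and $Z'\supset Z:D$. Let $\cN$ be its kernel and $k:=k(D)$.

Let $T\subset\pi_*\cN$ be the largest subsheaf with $\mu^-(T)>b$, and let $\cN'\subset\cN$ be the saturation of the image of $\pi^*T$. Then $\pi_*\cN'$ contains $T$, and is generically a quotient of $T(-c)^{\oplus M}$. Thus $\mu^-(\pi_*\cN')>b-cl$. Let $\rho$ be the rank of $\cN/\cN'$. The sheaf $\pi_*(\cN/\cN')$ is the quotient of $\pi_*\cN/T$, which has $\mu^+\leq b$, by a sheaf of bounded rank with $\mu^->b-cl$. Therefore
\[
v_1\big(\pi_*(\pi^*F/\cN')\big)=v_1\big(\pi_*(\cN/\cN')\big)+v_1(\pi_*I')\leq b\rho-k+O(1).
\]
On the other hand, $\pi_*(\pi^*F/\cN')$ is a quotient of $F(-c)^{\oplus M}$, so its slope is at least $-x_1-cl$. We obtain
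\[
2\lambda\rho+k\leq(\rho+1)x_1+O(1).
\]
For large $\lambda$ this forces $\rho=0$ and $k\leq x_1+O(1)$. In particular $\cN'=\cN$.

By \eqref{eq_res}, there is a surjection $F^{\oplus M}\to Q:=(\pi_*I')(c)$ whose kernel is an extension of $(\pi_*\cN)(c)$ by $F\otimes\cK$. Both sheaves have $\mu^->b$, the second because $\mu^-(F\otimes\cK)>-x_1-c'l$. So $Q$ is a quotient of $F^{\oplus M}$ in $\cA^b$, and $\mu_1-\bar\mu\leq W(Q)/v_1^b(Q)$. Now $v_1^b(Q)=2\lambda-k+O(1)\geq\lambda$. Neutrality gives $d(Z')/n\geq\lambda^2-k(\lambda+l)$, and hence
\[
W(Q)\leq\frac{k^2}{2}-\frac{x_1+x_2}{2}k+k\lambda+O(\lambda)=\frac k2(k-x_1)+\frac k2(2\lambda-x_2)+O(\lambda)\leq O(\lambda).
\]

\medskip
\noindent\textbf{Step 2.} We apply Theorem \ref{thm_BMT} to the factors.

By Step 1, $W(E_i)=(\mu_i-\bar\mu)v_1^b(E_i)\leq O(1)\,v_1^b(E_i)$. Since $\sum W(E_i)=O(\lambda)$, it follows that
\[
\sum|W(E_i)|=O(\lambda).
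\]
As $b\in\ZZ$, we have $v_1^b(E_i)\geq1/(l^3n)$, and so $\mu_i=O(\lambda)$. The inequality $\Delta(E_i)\geq0$ reads $a^2v_0^2+2\mu_iv_0v_1^b\leq(v_1^b)^2$. It gives $|v_0(E_i)|\leq O(\lambda^{-1})v_1^b(E_i)$, and then $|v_2^b(E_i)|\leq O(\lambda)v_1^b(E_i)$.

The last inequality of Theorem \ref{thm_BMT} is equivalent to $6v_3^b(E_i)\leq a^2v_1^b(E_i)+4\mu_iv_2^b(E_i)$. Summing over $i$, we get
\[
6v_3^b(E)\leq a^2v_1^b(E)+4\bar\mu\,v_2^b(E)+O(\lambda)\sum|W(E_i)|.
\]
By \eqref{eq_vE}, this yields $3e(Z)/n\leq(6+8\eta)\lambda^3+O(\lambda^2)$.
\end{proof}

\begin{corollary}\label{cor_surface}
For every $\epsilon>0$ there is a constant $C'_\epsilon$ such that $\dft_S(Z)\leq\epsilon k(S)^3+C'_\epsilon$ for every prime divisor $S$ and every curve $Z\subset S$.
\end{corollary}

\begin{proof}
Put $k=k(S)$ and $d(Z)=n\lambda^2$. By Lemma \ref{lem_twist} we may assume $\lambda\leq k$. Multiplying $I_{Z/S}$ by sections of $\oh_S(lH)$ preserves the defect, so we may instead assume $k^2\leq\lambda^2<k^2+kl$. Then $Z$ is neutral. Indeed $d(Z_S)\leq nk(k+l)$, and $d(Z_{S'})\leq d(S\cap S')=nk(S')k$ for a prime $S'\neq S$. Since $kd(Z)+d(Z)^2/(kn)\geq2n\lambda^3$ and $\lambda=O(k)$, Proposition \ref{prop_neutral} gives the result.
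\end{proof}

\subsection{An asymptotic Reider theorem}

\begin{lemma}\label{lem_convex}
Let $0<\alpha\leq\beta$. Let $A$ be a convex piecewise linear function on $[0,s_\infty]$ with $A(0)=\alpha\beta$, $A(s_\infty)=0$, $A\geq0$ and $-A'\geq\sqrt A$. Assume $A(s)\geq(\alpha-s)(\beta-s)$ for $s\leq\min\{\beta,s_\infty\}$. Then
\[
\int_0^{s_\infty}(A'^2+2A)\,ds\leq\alpha\beta(\alpha+\beta).
\]
\end{lemma}

\begin{proof}
Let $P$ be a monic quadratic polynomial with $A\geq P$ on $[s_1,s_2]$ and $A(s_1)=P(s_1)$. We have $A'^2+2A-(AP')'=A'(A-P)'$. Since $A'$ is non-positive and non-decreasing, integration by parts gives
\begin{equation}\label{eq_compare}
\int_{s_1}^{s_2}(A'^2+2A)\,ds\leq\big[AP'\big]_{s_1}^{s_2}.
\end{equation}

Put $m(s):=s+\sqrt{A(s)}$. Let $U$ be the set of $s$ such that $m(s)\leq m(s')$ for all $s'\geq s$. It is a finite union of points and closed intervals, and it contains $s_\infty$. Its least element $s_*$ minimizes $m$.

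On an interval contained in $U$ we have $m'\geq0$, so $\sqrt A\leq-A'\leq2\sqrt A$. This gives $A'^2+2A\leq-(2A^{3/2})'$. On a gap $(s_1,s_2)$ of $U$ we have $m\geq m(s_1)=m(s_2)$. There \eqref{eq_compare}, with $P=(m(s_1)-s)^2$, bounds the integral by $[-2A^{3/2}]_{s_1}^{s_2}$. So the integral over $[s_*,s_\infty]$ is at most $2A(s_*)^{3/2}$.

Finally $m(s_*)\leq m(0)=\sqrt{\alpha\beta}\leq\frac12(\alpha+\beta)$. By \eqref{eq_compare} with $P=(\alpha-s)(\beta-s)$, the integral over $[0,s_*]$ is at most
\[
\alpha\beta(\alpha+\beta)-A(s_*)(\alpha+\beta-2s_*)\leq\alpha\beta(\alpha+\beta)-2A(s_*)^{3/2}.\qedhere
\]
\end{proof}

\begin{theorem}\label{thm_reider}
For every $\epsilon>0$ there is a constant $d_\epsilon$ with the following property. Let $Z$ be a curve on $X$ or on a reduction, of degree $n\alpha\beta\geq d_\epsilon$, where $0<\alpha\leq\beta$. If $e(Z)>(1+\epsilon)(\alpha+\beta)d(Z)$, then there is an effective divisor $D$ with
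\[
k(D)<\alpha\qquad\text{and}\qquad d(Z:D)<n\big(\alpha-k(D)\big)\big(\beta-k(D)\big).
\]
\end{theorem}

\begin{proof}
Suppose there is no such $D$. We define curves $Z_0=Z,Z_1,\dots$ and put $A_i:=d(Z_i)/n$. Given $Z_{i-1}$, consider the ratios $d((Z_{i-1})_S)/(nk(S))$ for prime divisors $S$. Only finitely many values exceed $\sqrt{A_{i-1}}$. If there are any, let $y_i$ be the largest, attained at $S_i$, and put $Z_i:=Z_{i-1}:S_i$ and $k_i:=k(S_i)$. The process stops at a neutral curve $Z_r$.

Since $Z_i\subset Z_{i-1}$, the $y_i$ do not increase. We have $A_{i-1}-A_i=k_iy_i$, so $\sqrt{A_{i-1}}-\sqrt{A_i}\geq k_i/2$. Hence $r\leq\sum k_i\leq2\sqrt{A_0}$.

Let $A(s)$ be the piecewise linear function with value $A_i$ at $s_i:=k_1+\dots+k_i$ and value $0$ at $s_\infty:=s_r+\sqrt{A_r}$. It is convex and $-A'\geq\sqrt A$. Let $P_+$ be the convex function equal to $(\alpha-s)(\beta-s)$ for $s\leq\alpha$ and to $0$ for $s\geq\alpha$. By assumption $A(s_i)\geq P_+(s_i)$ for $0\leq i\leq r$. The case $i=r$ gives $s_\infty\geq\alpha$. Thus $A\geq P_+$ at all vertices, hence everywhere, and Lemma \ref{lem_convex} applies.

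By \eqref{eq_resid}, Proposition \ref{prop_neutral} and Corollary \ref{cor_surface}, as $A_0\to\infty$ we have
\begin{align*}
\frac{e(Z)}{n}&\leq\sum_{i=1}^r\big(k_iy_i^2+k_i^2y_i+2k_iA_i\big)+2A_r^{3/2}+o(A_0^{3/2})\\
&=\int_0^{s_\infty}(A'^2+2A)\,ds+o(A_0^{3/2})\leq\big(1+o(1)\big)\alpha\beta(\alpha+\beta).
\end{align*}
This is a contradiction once $d(Z)$ is large.
\end{proof}

\section{Singular surfaces}\label{sec_surf}

\subsection{Local invariants}

Let $\Sigma$ be a reduced divisor and $\Gamma\subset\Sigma$ an integral curve. Let $(\oh,\fm)$ be the local ring of $\Sigma$ at the generic point of $\Gamma$, with normalization $\toh$. Let $\cJ\subset\oh$ be the Jacobian ideal, generated by the partial derivatives of an equation of $\Sigma$. Taking lengths over $\oh$, put
\begin{align*}
\delta_\Gamma&:=\len(\toh/\oh),& m_\Gamma&:=\len(\toh/\fm\toh),\\
\kappa_\Gamma&:=\len(\toh/\cJ\toh),& \tau_\Gamma&:=\len(\oh/\cJ).
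\end{align*}
Set $\delta(\Sigma):=\sum_\Gamma\delta_\Gamma d(\Gamma)$, and define $\kappa(\Sigma)$ and $\tau(\Sigma)$ likewise. These definitions also make sense on reductions, but in the rest of this section we work over $\CC$.

A general transversal slice of $\Sigma$ along $\Gamma$ is a plane curve germ with delta invariant $\delta_\Gamma$ and multiplicity $m_\Gamma$. Let $r_\Gamma$ be its number of branches. The ideal $\cJ\toh$ is the product of the conductor and the ramification ideal \cite{Piene}. Since $\delta_\Gamma\geq\binom{m_\Gamma}{2}$ and $\cJ\subset\cJ\toh$, we get
\begin{equation}\label{eq_local}
\kappa_\Gamma=2\delta_\Gamma+m_\Gamma-r_\Gamma,\qquad 2\delta_\Gamma\leq\kappa_\Gamma\leq3\delta_\Gamma,\qquad \kappa_\Gamma\leq\delta_\Gamma+\tau_\Gamma.
\end{equation}

Let $S$ be a prime divisor. Let $Y$ be the minimal resolution of its normalization, with the map $\nu\colon Y\to X$. We write $H$ also for $\nu^*H$. The conductor divisor $\fC$ on $Y$ is effective, and $K_Y+\fC=\nu^*S$. Therefore
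\begin{equation}\label{eq_adj}
2\delta(S)=\fC\cdot H=k(S)^2n-K_Y\cdot H.
\end{equation}
A component of $\fC$ that is not contracted by $\nu$ corresponds to a branch of a slice. Its coefficient is twice the delta invariant of the branch, plus the intersection number of the branch with the other branches. So coefficient $1$ occurs only at an ordinary node. A singular branch has coefficient at most $3$ only at an ordinary cusp, where the coefficient is $2$.

The divisor $H$ is nef and big on $Y$, and positive on $(-1)$-curves. By the cone theorem, one of the following holds:
\begin{itemize}
\item $K_Y+H$ is nef;
\item $Y=\PP^2$, and $H$ is the class of a line or a conic;
\item $Y$ is a \emph{scroll}, that is, a $\PP^1$-bundle $\varpi\colon Y\to B$ over a curve of genus $q$, whose rulings $\ell$ satisfy $H\cdot\ell=1$.
\end{itemize}
In each case $(K_Y+H)\cdot H\geq-2$, so
\begin{equation}\label{eq_delta}
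2\delta(S)\leq k(S)^2n+k(S)n+2.
\end{equation}

\subsection{Hyperplane sections}\label{sec_hyp}

A \emph{hyperplane section} is an effective divisor $S\equiv H$. It is necessarily prime. We fix one, take $H=S$, and write $\oh_S(1)=\oh_S(S)=\omega_S$. We abbreviate $\delta(S),\kappa(S),\tau(S)$ to $\delta,\kappa,\tau$, and put
\[
\gamma:=n-\delta=\tfrac12(K_Y+H)\cdot H.
\]

\begin{lemma}\label{lem_bog}
We have $\tau\leq\frac23n+c_2H$. Consequently $12h\geq\frac43n+\kappa-\delta$.
\end{lemma}

\begin{proof}
The kernel $T'$ of $T_X\to\oh_S(1)$ has $c_1(T')=-H$ and $H\cdot\ch_2(T')=\tau-\frac n2-c_2H$. Since $T_X$ is stable, a subsheaf of $T'$ of rank one or two has slope at most $-\frac12<-\frac13$. So $T'$ is stable, and the Bogomolov inequality $6H\cdot\ch_2(T')\leq n$ is the first claim. The second follows from \eqref{eq_local}.
\end{proof}

\begin{lemma}\label{lem_node}
Suppose that $S$ has an ordinary node along $\Gamma$, and let $\Gamma^+\subset Y$ be the reduced union of the curves dominating $\Gamma$. Then $Y\neq\PP^2$. Moreover:
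\begin{enumerate}[(i)]
\item if $Y$ is a scroll and $\Gamma^+$ contains no ruling, then $-K_Y\cdot\Gamma^+\leq(1-q)\,\Gamma^+\cdot\ell$;
\item if $\Gamma^+$ consists of two smooth rational curves, then $-K_Y\cdot\Gamma^+\leq2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $j\colon\bar\Gamma\to Y$ be the normalization of $\Gamma^+$, and let $\iota$ be the involution of $\bar\Gamma$ over $\Gamma$. The difference of the two differentials
\[
j^*T_Y\oplus(j\iota)^*T_Y\to(\nu j)^*T_X
\]
is generically surjective, so its image has degree at most $0$. This is impossible if $T_Y$ is ample. The kernel $L$ is a line bundle with $\deg L\geq-2K_Y\cdot\Gamma^+$, and its first projection is generically the tangent line of $\Gamma^+$. So $L$ injects into $(\varpi j)^*T_B$ in case (i), and into $T_{\bar\Gamma}$ in case (ii).
\end{proof}

\begin{lemma}\label{lem_double}
Let $Y'\to B$ be a $\PP^1$-bundle and $\nu'\colon Y'\to X$ a morphism birational onto $S$. Assume that $\nu'$ maps each ruling $\ell$ birationally onto its image, and embeds the general one. Let $[Y']$ be the class of the image of $\phi\colon Y'\to X\times B$. Then $c_2H\leq[Y']^2$. If $\nu'^*\rH^3(X,\QQ)=0$, then $[Y']^2=2H\cdot\ell$.
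\end{lemma}

\begin{proof}
The map $\phi$ identifies finitely many pairs of points and kills finitely many tangent directions. So its double point scheme is finite, and the double point formula \cite[Section 9.3]{Fulton} gives $[Y']^2\geq c_2(\nu'^*T_X-T_{Y'/B})$. The right side equals $c_2H$, because $c_1(T_{Y'/B})^2=0$. Under the last hypothesis, the K\"unneth decomposition is $[Y']=\nu'_*[\ell]\otimes1+[S]\otimes[\mathrm{pt}]$.
\end{proof}

\begin{proposition}\label{prop_sections}
Either $K_Y+H$ is nef or $Y$ is a scroll. We have $\gamma\geq0$, and at least one of the following holds:
\begin{enumerate}[(a)]
\item $\kappa\leq2n$;
\item $n\leq\max\{9,4\gamma+8\}$;
\item $S$ is singular along two integral curves, each of degree at least $\delta/4$, and no non-zero section of $\oh_S(2)$ vanishes on both.
\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{Case 1.} $K_Y+H$ is nef.

Then $\gamma\geq0$ and $0\leq(K_Y+H)^2=K_Y^2+4\gamma-n$. If $n>4\gamma+8$, then $K_Y\cdot H<0$ and $K_Y^2\geq9$. This forces $Y=\PP^2$ and $(K_Y+H)^2=0$, so $n=9$. Hence (b) holds.

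\medskip
\noindent\textbf{Case 2.} $Y=\PP^2$ and $n\in\{1,4\}$.

We show that this does not occur. The lines that are not embedded by $\nu$ form a family of dimension at most one, and only finitely many lines lie in $\fC$. So Lemma \ref{lem_double} applies to the blow-up of a general point. If $n=1$, it gives $c_2H\leq2$, contradicting $h\geq1$.

If $n=4$, it gives $c_2H\leq4$, so $\tau\leq6$. Here $\delta=5$, and so $10\leq\kappa\leq11$. As $\kappa$ is the $H$-degree of a divisor on $Y$, it is even. Thus $\kappa=2\delta$, and all branches of all slices are smooth. The singular germs with smooth branches and $\delta_\Gamma\leq5$ are of type $A_{2i-1}$ or $D_{2i}$, with $(\delta_\Gamma,\tau_\Gamma)=(i,2i-1)$ or $(i+1,2i)$. Except for $A_1$, they satisfy $\tau_\Gamma\geq\frac43\delta_\Gamma$. Since $\tau<\frac43\delta$, there is a node, contradicting Lemma \ref{lem_node}.

\medskip
From now on $Y$ is a scroll. Then $-K_Y\equiv2H-(n+2\gamma)\ell$, $\gamma=q-1$ and $\fC\cdot\ell=3$.

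Suppose that $\nu$ contracts a curve to a point $x$. This curve is a section $B_0$ with $B_0^2=-n$. Let $m$ be the multiplicity of $S$ at $x$, and let $o\geq1$ be the order of $\fm_x$ along $B_0$. Then $m\geq-(oB_0)^2=o^2n$. Consider the strict transform of $S$ in the blow-up of $X$ at $x$. The minimal resolution of its normalization dominates $Y$, and its conductor divisor has coefficient $\operatorname{ord}_{B_0}\fC-(m-2)o\geq0$ along $B_0$. Thus $(o^2n-2)o\leq3$, and so
\begin{equation}\label{eq_cone}
o=1\quad\text{and}\quad n\leq5.
\end{equation}

\medskip
\noindent\textbf{Case 3.} $Y$ is a scroll and $\nu$ embeds the general ruling.

Suppose first that $\nu^*\rH^3(X,\QQ)=0$. By Lemma \ref{lem_double}, $c_2H\leq2$, so $n\geq5$. Lemma \ref{lem_bog} then gives $\tau\leq n$. By \eqref{eq_local}, $\delta\leq\tau\leq n$ and $\kappa\leq2n$. Thus $\gamma\geq0$ and (a) holds.

Now suppose that $\nu^*\rH^3(X,\QQ)\neq0$. Then $q\geq1$, so $\gamma\geq0$. By \eqref{eq_cone}, either (b) holds or $\nu$ is finite, and we assume the latter. Let $R$ be the ramification divisor of $\nu$, so that $R\cdot H=\kappa-2\delta$.

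Assume that $R=\varpi^*R_0$ is a sum of rulings. The non-zero map $\rH^1(\Omega_X^2)\to\rH^1(\omega_Y)$ factors through $\rH^1(\omega_Y(-R))=\rH^1(B,\oh_B(R_0))^\vee$. So $\deg R_0\leq2q-2=2\gamma$, which is (a).

Otherwise $R$ has a horizontal component $\Gamma_0$. Since $\fC\cdot\ell=3$, the horizontal part of $\fC$ is $2\Gamma_0+\Gamma'$, where $\Gamma_0$ and $\Gamma'$ are sections lying over an ordinary cusp and an ordinary node. As $q\geq1$, the second branch of the node is not a ruling. So $\nu$ identifies points of $\Gamma'\cong B$ by a non-trivial involution $\iota$.

The class $(\nu\times\nu)^*[\Delta_X]$ is represented by a $1$-cycle on $Y\times_XY$. The two branches of the node are transversal, so the push-forward $\Xi$ of this cycle to $B\times B$ is the graph of $\iota$ plus a multiple of $\Delta_B$. The degree of $\Xi$ over $B$ is $S\cdot\ell=1$, so this multiple is zero. Lemma \ref{lem_double} and the Hurwitz formula give
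\[
c_2H\leq[Y]^2=\Xi\cdot\Delta_B\leq2q+2=2\gamma+4.
\]
Hence $\kappa\leq\delta+\tau\leq\frac53n+\gamma+4$. If (a) fails, then $n\leq3\gamma+9$, and (b) holds.

\medskip
\noindent\textbf{Case 4.} $Y$ is a scroll and $\nu$ does not embed the general ruling.

By \eqref{eq_cone}, the failure does not happen on a contracted curve. Since $\fC\cdot\ell=3$, the horizontal part of $\fC$ is $\Gamma''+\Gamma'$, where $\Gamma'$ is a section not contained in $\Gamma''$, and one of the following holds.
\begin{itemize}
\item Two points of the general ruling are identified. They sweep out a reduced bisection $\Gamma''$, which lies over an ordinary node.
\item The general ruling is ramified at a point. This point sweeps out a section $\Gamma_0$ lying over an ordinary cusp, and $\Gamma''=2\Gamma_0$.
\end{itemize}
Put $y:=H\cdot\Gamma''-n$. Then
\begin{gather*}
\Gamma''\cdot\Gamma'=y+\Gamma'^2,\qquad 2H\cdot\Gamma'=n+\Gamma'^2,\\
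-K_Y\cdot\Gamma''=2y-4\gamma,\qquad -K_Y\cdot\Gamma'=\Gamma'^2-2\gamma.
\end{gather*}

We claim that $\Gamma'^2\leq\gamma$. If $\Gamma'$ is contracted, then $\Gamma'^2=-n\leq-1\leq\gamma$. Otherwise it lies over a node, whose second branch is $\Gamma'$ itself or a ruling. In the first situation, apply Lemma \ref{lem_node}(i). In the second, $q=0$ and Lemma \ref{lem_node}(ii) gives $\Gamma'^2\leq-2$. This proves the claim, and so $y\geq-\Gamma'^2\geq-\gamma$.

If $\Gamma''$ lies over a node, Lemma \ref{lem_node}(i) gives $y\leq\gamma$. If it lies over a cusp, let $t$ be a coordinate on $B$ and $s$ a fibre coordinate vanishing on $\Gamma_0$. Then $\nu_s=0$ along $\Gamma_0$. So $\det(\nu_t,\nu_{ss},\nu_{sss})$ is a global section of $\omega_B\otimes T_{Y/B}^{-5}|_{\Gamma_0}$, and it is non-zero because the cusp is ordinary. As $\Gamma_0^2=y$, this gives $5y\leq2\gamma$.

In both situations we conclude that $\gamma\geq0$ and $|y|\leq\gamma$. Hence $H\cdot\Gamma''\geq\delta$ and $2H\cdot\Gamma'\geq n-y\geq\delta>0$. So the images of $\Gamma''$ and $\Gamma'$ are curves of degree at least $\delta/4$. A section of $\oh_S(2)$ vanishing on both gives a section of $2H-\Gamma''-\Gamma'$, which has negative degree on $\ell$. Thus (c) holds.
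\end{proof}

\begin{lemma}\label{lem_h0}
Assume $n\geq3$ and $n>4\gamma$. If $L$ is a divisor on $Y$ with $L\cdot H<n$, then
\[
h^0(Y,L)\leq\max\{L\cdot H-\gamma,\ \gamma+1\}.
\]
\end{lemma}

\begin{proof}
On a smooth curve of genus $\gamma+1$, a line bundle of degree $x$ has $h^0=x-\gamma$ if $x>2\gamma$. It has $h^0\leq\gamma+1$ if $x=2\gamma$, and $h^0\leq\gamma$ if $x<2\gamma$.

Suppose that $K_Y+H$ is nef. Then $K_Y^2\geq n-4\gamma>0$ and $-K_Y\cdot H=n-2\gamma\geq2$. So $Y$ is rational and $-K_Y$ is effective. On such a surface, a nef divisor of anticanonical degree at least $2$ is base point free \cite[Theorem III.1]{Har}. Hence $|H|$ contains a smooth curve of genus $\gamma+1$. Since $\rH^0(L-H)=0$, restriction to this curve proves the claim.

Suppose that $Y$ is a scroll. We may replace $L$ by its moving part. Put $z:=L\cdot\ell$. From $0\leq L^2=z(2L\cdot H-zn)$ we get $z\leq1$. If $z=0$, then $L$ is pulled back from $B$ and we are done. If $z=1$, a general member $B'$ of $|L|$ is irreducible by Bertini's theorem, so it is a section. We have $h^0(L)\leq1+h^0(L|_{B'})$, and $L|_{B'}$ has degree $x=2L\cdot H-n\leq L\cdot H-1$. This proves the claim unless $x=2\gamma$. In that case $n$ is even, and $h^0(L)\leq\gamma+2\leq n/2=L\cdot H-\gamma$.
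\end{proof}

\section{Bound of the genus}\label{sec_bound}

In this section we prove Theorem \ref{thm_genus}. Suppose that it fails, and let $C\subset X$ be a curve of least degree violating it. We write $d=d(C)$ and $e=e(C)$, so that
\[
w:=ne-nd-d^2
\]
is a positive integer. We first prove two inequalities for the singularities of surfaces along $C$. We then contradict them in characteristic $p$.

\subsection{Surfaces of higher degree}

Let $\Sigma$ be a reduced divisor. We call a component $\Gamma$ of $C$ \emph{special} for $\Sigma$ if $C$ is generically reduced along $\Gamma$, exactly one component of $\Sigma$ contains $\Gamma$, $m_\Gamma\geq3$, and $\cJ^3=\cJ^3\toh$. Put $\kappa'_\Gamma:=\kappa_\Gamma-1$ if $\Gamma$ is special, and $\kappa'_\Gamma:=\kappa_\Gamma$ otherwise. Define
\[
\kappa_C(\Sigma):=\sum_{\Gamma\subset C\cap\Sigma}\kappa'_\Gamma\,d(\Gamma),\qquad \sigma_0:=\max\Big\{2,\ \frac{21n+2d+7}{12n}\Big\}.
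\]

\begin{lemma}\label{lem_high}
If $K:=k(\Sigma)\geq2$, then $\kappa_C(\Sigma)\leq\sigma_0nK^2$. Moreover, $2\sigma_0d/n<(e/d)^2$.
\end{lemma}

\begin{proof}
Let $a_\Gamma\geq1$ be the multiplicity of $C$ along $\Gamma$. We claim that $\kappa'_\Gamma\leq\frac73\delta_\Gamma+\frac23a_\Gamma$. By \eqref{eq_local}, this holds if $3(m_\Gamma-r_\Gamma)\leq\delta_\Gamma+2a_\Gamma$. The latter inequality fails only when
\[
a_\Gamma=r_\Gamma=1,\qquad m_\Gamma\in\{3,4\},\qquad \delta_\Gamma=\binom{m_\Gamma}{2}.
\]
In that case the germ $f(x,y)=0$ is unibranch and is resolved by one blow-up, so $x$ and $y$ can be chosen of orders $m_\Gamma$ and $m_\Gamma+1$. Then $f_y$ generates $\cJ\toh$, and $f_x/f_y=-dy/dx$ is a uniformizer of $\toh$. Its powers of exponent at most $3$ generate $\toh$ over $\oh$, so $\cJ^3=\cJ^3\toh$. Thus $\Gamma$ is special, and the claim holds again.

By \eqref{eq_delta} and Proposition \ref{prop_sections}, every prime divisor $S$ has $2\delta(S)\leq k(S)^2n+k(S)(n+1)$. Adding the pairwise intersections of the components, we get
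\[
2\delta(\Sigma)\leq K^2n+K(n+1)\leq\tfrac12K^2(3n+1).
\]
So $\kappa_C(\Sigma)\leq\frac7{12}K^2(3n+1)+\frac16K^2d\leq\sigma_0nK^2$.

For the second statement, note that $ne/d=n+d+w/d$. In particular $4d/n<(e/d)^2$. It remains to prove $d(21n+2d+7)<6(n+d+w/d)^2$. Since $w\geq1$, it suffices to show
\[
\psi(d)+12\Big(1+\frac nd\Big)>0,\qquad\text{where }\psi(x):=4x^2-(9n+7)x+6n^2.
\]
The minimum of $\psi$ is $\frac1{16}(15n^2-126n-49)>-20$, which settles $d\leq\frac32n$. The function $\psi$ increases for $x\geq\frac{3n+1}{2}$. We have $\psi(\frac{3n+1}{2})=\frac32(n-3)^2-16\geq-16$, which settles $\frac32n<d\leq2n$. Finally $\psi(2n)=4n^2-14n\geq-12$, which settles $d\geq2n$.
\end{proof}

\subsection{Surfaces of degree one}

Let $S$ be a hyperplane section, with the notation of Section \ref{sec_hyp}. Put
\[
d_1:=d(C:S),\qquad d_2:=d(C_S),\qquad G:=I_{C_S/S}.
\]
Let $G^{-1}:=\mathcal{H}om(G,\oh_S)$, and let $\ft:=G\cdot G^{-1}\subset\oh_S$ be the trace ideal. For an integral curve $\Gamma\subset S$, put $N_\Gamma:=\len(\toh/\ft\toh)$. Define
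\[
N:=\sum N_\Gamma d(\Gamma),\qquad \delta_1:=\sum_{N_\Gamma>0}\delta_\Gamma d(\Gamma),\qquad \kappa_1:=\sum_{N_\Gamma>0}\kappa_\Gamma d(\Gamma).
\]
Only components of $C$ contribute to these sums. If $u\in G$ generates $G\toh$ and $\mathfrak c\subset\oh$ is the conductor, then $u^{-1}\mathfrak c\subset G^{-1}$. So $\mathfrak c\subset\ft$ and $N\leq2\delta_1$. The two numbers to be compared are
\[
\Theta:=\min_{0\leq x\leq1}\Big((1-x)N+\frac{x^2}{2}\kappa_1\Big)-n,\qquad
\theta:=\frac{ne}{d}-n-d_2=d_1+\frac wd>0.
\]

\begin{proposition}\label{prop_one}
We have $\frac\delta n\Theta<\theta$.
\end{proposition}

\begin{proof}
Suppose that $\frac\delta n\Theta\geq\theta$. Since $\delta\leq n$, we have $\Theta\geq\theta>0$. Taking $x=0$, $x=1$ and $x=\frac23$, we find
\begin{equation}\label{eq_first}
N>n,\qquad \kappa\geq\kappa_1>2n,\qquad \theta\leq\Theta\leq\tfrac43\delta_1-n\leq\tfrac n3.
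\end{equation}
In particular $d_2>0$, $d_1<n/3$, $\delta_1>\frac34n$ and $n>4\gamma$.

\medskip
\noindent\textbf{Step 1.} We use the minimality of $C$.

Put $j:=n-d_2$ and $t:=e(C_S)-3d_2+n$. Note that $t\equiv j\pmod 2$.

Suppose that $d_1=0$. Then $C\subset S$, and Lemma \ref{lem_twist} gives $j\geq0$. We have $w=nt-j^2$, so $t\geq1$. If $t\geq j$, then $\theta=\frac{nt-j^2}{n-j}\geq1$. Hence, for any $d_1$,
\begin{equation}\label{eq_small}
\theta<1\quad\Longrightarrow\quad d_1=0,\quad j\geq t+2,\quad nt>j^2,\quad n\geq9.
\end{equation}
Together with \eqref{eq_first}, this shows that $n\geq3$.

Suppose that $d_1>0$. Then $C:S$ and $C_S$ both satisfy Theorem \ref{thm_genus}, and \eqref{eq_resid} gives $w\leq2d_1j$. So $j\geq1$. Using the bound for $C:S$ alone, \eqref{eq_resid} gives
\[
nt>j(j-2d_1)\geq-d_1^2.
\]
If $d_1=1$, this and parity imply $t\geq1$. In general $t>-d_1/3>-n/9$, and so $2-t\leq d_1$ when $d_1\geq2$. In all cases $2h+t>0$.

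\medskip
\noindent\textbf{Step 2.} We bound $N$.

Riemann--Roch gives
\[
\chi(G(1))=h+\frac{t-j}{2},\qquad \chi(G(2))=h+\frac{t+j}{2}>0.
\]
Let $A$ be the sum of the non-contracted components of the divisor of $\ft\oh_Y$, with their multiplicities. Then $A\cdot H=N>n$. Since $G\subset\ft$, we get $\rH^0(G(1))\subset\rH^0(Y,H-A)=0$. So
\[
h^0(G^{-1})=h^2(G(1))\geq\chi(G(1)),\qquad h^0(G^{-1})\geq1.
\]
Next, $\rH^2(G(2))$ is dual to $\operatorname{Hom}(G(1),\oh_S)$. A non-zero map would identify $G(1)$ with the ideal of a curve of degree $-j$. This forces $j=0$, $C=C_S$ and $G\cong\oh_S(-1)$, whence $w=0$. So $h^0(G(2))\geq\chi(G(2))>0$. Hopf's lemma says that $\dim UV\geq\dim U+\dim V-1$ for non-zero finite-dimensional subspaces $U,V\subset\CC(S)$. It gives
\begin{equation}\label{eq_hopf}
h^0(Y,2H-A)\geq h^0(\ft(2))\geq\max\{1,\ 2h+t-1\}.
\end{equation}

In case (c) of Proposition \ref{prop_sections}, \eqref{eq_hopf} shows that $N_\Gamma=0$ for one of the two curves. Then $\delta_1\leq\frac34\delta$, contradicting \eqref{eq_first}. Case (a) also contradicts \eqref{eq_first}. So $n\leq\max\{9,4\gamma+8\}$.

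By Lemma \ref{lem_bog} and \eqref{eq_first},
\begin{equation}\label{eq_h}
12h>\tfrac73n+\gamma.
\end{equation}
This implies $2h\geq\gamma+2$: use $h\geq1$ if $\gamma=0$, and $n\geq4\gamma+1$ otherwise. Lemma \ref{lem_h0} and \eqref{eq_hopf} give
\[
2h+t-1\leq\max\{2n-N-\gamma,\ \gamma+1\}\leq2n-N-\gamma+1,
\]
where the last inequality uses $N\leq2\delta$. If $t\geq1$, the maximum must be its first entry. Hence
\begin{equation}\label{eq_N}
N\leq n+\delta-2h+\zeta,\qquad \zeta:=\begin{cases}1-t,&t\geq1,\\ 2-t,&t\leq0.\end{cases}
\end{equation}

\medskip
\noindent\textbf{Step 3.} We bound $\Theta$.

Take $x=\frac12$, and use \eqref{eq_N}, Lemma \ref{lem_bog} and $\kappa\leq3\delta$. We obtain
\[
\Theta\leq\frac N2+\frac\kappa8-n\leq\frac{7\delta}{12}+\frac{\kappa}{24}-\frac{11n}{18}+\frac\zeta2\leq\Theta_0+\frac\zeta2,\qquad \Theta_0:=\frac{7n-51\gamma}{72}.
\]
For $\gamma=0,1,2$ we have $n\leq9,12,16$ and $\Theta_0\leq\frac{63}{72},\frac{33}{72},\frac{10}{72}$ respectively. For $\gamma\geq3$ we have $\Theta_0<0$.

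If $t\leq0$, then $d_1\geq2$ and $\zeta\leq d_1$, so $\Theta\leq\frac78+\frac{d_1}{2}<\theta$. Hence $t\geq1$, and
\[
0<\theta\leq\Theta\leq\Theta_0-\frac{t-1}{2}<1.
\]
So $t\leq2$, $\gamma\leq2$, $n\leq16$, and \eqref{eq_small} applies.

If $t=2$, then $\gamma=0$, so $n=9$ and $j=4$. This gives $\theta=\frac25>\frac38\geq\Theta$, a contradiction.

If $t=1$, then $j=3$, $n\geq10$ and $\theta=\frac{n-9}{n-3}\geq\frac17>\frac{10}{72}$. So $\gamma=1$ and $n\in\{10,11,12\}$. By \eqref{eq_h}, $h\geq3$. From $N\leq2n-1-2h$ and $\kappa\leq3n-3$ we get $\Theta\leq\frac{3n-7}{8}-h$. As $\Theta>0$, this leaves $h=3$ and $n\in\{11,12\}$.

If $n=11$, then $\frac\delta n\Theta\leq\frac{10}{11}\cdot\frac14<\frac14=\theta$. If $n=12$, then $N\leq17$, and $\kappa\leq31$ by Lemma \ref{lem_bog}. Taking $x=\frac{17}{31}$ gives $\Theta\leq\frac{21}{62}$, so $\frac\delta n\Theta\leq\frac{77}{248}<\frac13=\theta$. Both cases contradict our assumption.
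\end{proof}

\subsection{Frobenius powers}

Enlarge $\Lambda$ so that $C$ and its components $\Gamma$ extend to flat families. We may assume that, on each reduction, $C$ is a curve with the same distinct integral components and the same multiplicities. We keep the names $C$ and $\Gamma$ there. The next lemma transfers the two estimates above to characteristic $p$.

\begin{lemma}\label{lem_transfer}
After inverting an element of $\Lambda$, the following holds. For every reduced divisor $\Sigma$ on a reduction with $k(\Sigma)\leq c_0$, there is a reduced divisor $\Sigma^\circ\subset X$ with $k(\Sigma^\circ)=k(\Sigma)$ that has the same local invariants along each component $\Gamma$ of $C$. The invariants in question are the number of components through $\Gamma$, the numbers $\delta_\Gamma,m_\Gamma,\kappa_\Gamma$, the lengths of $\cJ^3\toh/\cJ^3$ and $\oh/I_C\oh$, and also $N_\Gamma$ when $k(\Sigma)=1$.
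\end{lemma}

\begin{proof}
These divisors are parametrized by a scheme of finite type over $\Lambda$. Let $V$ be an integral locally closed subscheme of it. If $V$ does not dominate $\operatorname{Spec}\Lambda$, we remove it by inverting an element.

Otherwise its function field has characteristic zero. After a generically finite base change, the geometric components and the normalization of the generic divisor spread out to the components and normalizations of the fibres over a dense open set \cite[\S9]{EGA}. Each length in the statement is the generic length along $\Gamma$ of a coherent sheaf built from these data by finitely many images, cokernels, tensor products and $\mathcal{H}om$ sheaves. By generic flatness, over a smaller open set these constructions commute with base change and the lengths are constant. This open set has a point over $\Lambda\subset\CC$, which provides $\Sigma^\circ$. We conclude by Noetherian induction.
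\end{proof}

Now fix a reduction of characteristic $p$. Let $Z$ be the preimage of $C$ under the absolute Frobenius morphism, so that $I_Z=I_C^{[p]}$ is generated by $p$-th powers. Frobenius is flat and multiplies $\ch_i$ by $p^i$. So $Z$ is a curve with
\[
d(Z)=p^2d,\qquad e(Z)=p^3e.
\]
For an effective divisor $D$, put $\mathsf d(D):=d(Z:D)$. Given a reduced divisor $\Sigma$ and a component $\Gamma\subset\Sigma$ of $C$, let $J_D$ be the image of $(I_Z:f_D)$ in $\oh=\oh_{\Sigma,\Gamma}$. By \eqref{eq_resid},
\begin{equation}\label{eq_diff}
\mathsf d(D)-\mathsf d(D+\Sigma)=\sum_\Gamma\len(\oh/J_D)\,d(\Gamma).
\end{equation}

We use two standard facts about a fractional ideal $J$ of $\oh$ containing a non-zero-divisor. First, a general element of $J$ generates $J\toh$. Second, $\len(J/\xi J)=\len(\toh/\xi\toh)$ for every non-zero-divisor $\xi\in\oh$.

\begin{lemma}\label{lem_second}
Let $D$ be an effective divisor with support $\Sigma$ and all multiplicities smaller than $p$. Then $\len(J_D/J_{D-\Sigma})\leq\kappa'_\Gamma$ for each $\Gamma$. Consequently,
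\[
\mathsf d(D-\Sigma)-2\mathsf d(D)+\mathsf d(D+\Sigma)\leq\kappa_C(\Sigma).
\]
\end{lemma}

\begin{proof}
Write $f_D=\prod f_i^{a_i}$ and $f=\prod f_i$. Every derivation $\partial$ preserves $I_C^{[p]}$, and
\[
\partial(zf_D)=f_{D-\Sigma}\,(f\,\partial z+\xi z),\qquad \xi:=\sum a_i\frac{f}{f_i}\partial f_i.
\]
Hence $\xi J_D\subset J_{D-\Sigma}\subset J_D$. On the $i$-th component of $\Sigma$ we have $\xi=a_i\partial f$, with $a_i\neq0$ in the ground field. So $\xi\toh=\cJ\toh$ for general $\partial$, and the length is at most $\len(J_D/\xi J_D)=\kappa_\Gamma$.

Suppose that $\Gamma$ is special and equality holds. Only one component passes through $\Gamma$, so varying $\partial$ gives $\cJ J_D\subset J_{D-\Sigma}=\xi J_D$. Then $\xi^3J_D=\cJ^3J_D$ is an $\toh$-module. Thus $J_D\cong\toh$, which needs $m_\Gamma\geq3$ generators over $\oh$.

On the other hand, $I_C=(x,y)$ in the two-dimensional regular local ring of the 3-fold at $\Gamma$. The ideal $(x^p,y^p):f_D$ is a quotient of the syzygy module of $x^p,y^p,f_D$, which is free of rank two. So $J_D$ is generated by two elements, a contradiction.
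\end{proof}

\begin{lemma}\label{lem_drop}
Let $\Sigma=S$ have $k(S)=1$. Then for each $\Gamma$,
\[
\len(J_{(p-1)S}/J_0)\leq pN_\Gamma,\qquad \len(\oh/J_0)\leq p\big(\len(\oh/I_C\oh)+\delta_\Gamma\big).
\]
\end{lemma}

\begin{proof}
At the generic point of $\Gamma$ we have $G=I_C\oh$. Choose $u\in G$ and $\varphi\in G^{-1}$ with $u\toh=G\toh$ and $u\varphi\toh=\ft\toh$. Then $u^p\in J_0$, and $\len(\oh/u)=\len(\toh/G\toh)\leq\len(\toh/G)$. This proves the second inequality.

Lift $u$ and $u':=u\varphi$ to the local ring of the 3-fold, and let $f$ be an equation of $S$. Then $u'I_C\subset(u,f)$. If $zf^{p-1}\in I_C^{[p]}$, it follows that
\[
u'^pz\in(u^p,f^p):f^{p-1}=(u^p,f).
\]
Thus $u^p\oh\subset J_0\subset J_{(p-1)S}\subset\varphi^{-p}\oh$, and $\varphi^{-p}\oh/u^p\oh$ has length $pN_\Gamma$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm_genus}]
Choose real numbers $0<\alpha<\beta$ with
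\[
\alpha\beta=\frac dn,\qquad 1+\frac dn<\alpha+\beta<\frac ed.
\]
Then $(1-\alpha)(1-\beta)<0$, so $\alpha<1$. The integers $\delta,N,\kappa_1,d_2$ attached to hyperplane sections of $X$ take finitely many values. So by Lemma \ref{lem_high} and Proposition \ref{prop_one}, we can take $\alpha+\beta$ so close to $e/d$ that
\begin{equation}\label{eq_choice}
2\sigma_0\alpha\beta<(\alpha+\beta)^2\qquad\text{and}\qquad \frac\delta n\Theta<\theta':=n(\alpha+\beta)-n-d_2
\end{equation}
for every hyperplane section. Note that $\theta'>0$.

Take a reduction of large characteristic $p$. We apply Theorem \ref{thm_reider} to $Z$ and the pair $(\alpha p,\beta p)$. It shows that
\[
\mathsf d(D)-n\big(\alpha p-k(D)\big)\big(\beta p-k(D)\big)
\]
is negative for some effective $D$ with $k(D)<\alpha p$. Among these divisors, choose $D$ for which this number is least. Then $D\neq0$. Let $\Sigma$ be the support of $D$, and put $K:=k(\Sigma)$.

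\medskip
\noindent\textbf{Case 1.} $K\geq2$.

Put $\sigma:=\kappa_C(\Sigma)/(nK^2)$. Differentiate the equation of $\Sigma$ along a general section of $T_X(c_0H)$. This gives a section of $\oh_\Sigma(\Sigma+c_0H)$ that lies in the Jacobian ideal and is non-zero on each component. So $\kappa(\Sigma)\leq nK(K+c_0)$, and hence
\[
(\sigma-1)K\leq c_0.
\]
We also have $\sigma\leq\sigma_0$. For $K\geq c_0$ this follows from the last inequality, and for $K\leq c_0$ from Lemmas \ref{lem_high} and \ref{lem_transfer}.

Put $P:=\alpha p-k(D)$ and $Q:=\beta p-k(D)$. By the choice of $D$,
\[
\mathsf d(D)<nPQ,\qquad \mathsf d(D-\Sigma)-\mathsf d(D)\geq nK(P+Q+K).
\]
Let $m$ be the least integer with $mK\geq\frac{2PQ}{P+Q}$. Then $m-1<2P/K\leq P$, so all multiplicities of $D+(m-1)\Sigma$ are smaller than $k(D)+P<p$. For $1\leq i\leq m$, Lemma \ref{lem_second} gives
\[
\mathsf d\big(D+(i-1)\Sigma\big)-\mathsf d(D+i\Sigma)\geq nK(P+Q+K)-i\sigma nK^2.
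\]
We sum over $i$, use $\mathsf d(D+m\Sigma)\geq0$, and divide by $nmK$. This gives
\[
\frac{PQ}{mK}>P+Q+K-\frac\sigma2(mK+K).
\]
Since $\frac{2PQ}{P+Q}\leq mK<\frac{2PQ}{P+Q}+K$, we obtain
\[
\frac{P+Q}{2}\Big(1-\frac{2\sigma PQ}{(P+Q)^2}\Big)<(\sigma-1)K\leq c_0.
\]
Now $P+Q\geq(\beta-\alpha)p$. Also $P/Q\leq\alpha/\beta$, so $\frac{PQ}{(P+Q)^2}\leq\frac{\alpha\beta}{(\alpha+\beta)^2}$. By \eqref{eq_choice}, the left side is at least a fixed positive multiple of $p$. This is impossible for large $p$.

\medskip
\noindent\textbf{Case 2.} $K=1$.

Then $D=iS$ for a prime divisor $S$ and $0<i<p$. Let $\delta,N,\kappa_1,d_2,\Theta,\theta'$ refer to the hyperplane section $S^\circ\subset X$ given by Lemma \ref{lem_transfer}. For $0\leq j<p$, put $b_j:=\mathsf d(jS)-\mathsf d((j+1)S)$. Since $Z\cap pS$ is the Frobenius preimage of $C\cap S$, we have $\sum b_j=p^2d_2$.

By Lemma \ref{lem_drop}, a component with $N_\Gamma=0$ contributes the same amount to every $b_j$. So \eqref{eq_diff} and Lemmas \ref{lem_second} and \ref{lem_drop} give
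\[
0\leq b_{j-1}-b_j\leq\kappa_1,\qquad b_0-b_{p-1}\leq pN,\qquad b_0\leq p(d_2+\delta).
\]
Put $u:=1-i/p$ and $\Phi:=\sum_{j<i}b_j-ipd_2$. The inequality $\mathsf d(iS)<n(\alpha p-i)(\beta p-i)$ is equivalent to
\begin{equation}\label{eq_Phi}
\Phi>ip(\theta'+nu).
\end{equation}
Since $\Phi\leq ip\delta$, we get $u<\delta/n$.

Let $T(j):=\min\{\frac ji,\frac{p-j}{p-i}\}$. Summation by parts gives
\[
\Phi=iu\sum_{j=1}^{p-1}(b_{j-1}-b_j)T(j).
\]
For $0\leq x\leq1$ we have $T\leq1-x+\max\{0,T-1+x\}$. The graph of the last term is a triangle of base $px$ and height $x$, so its values at integers sum to at most $\frac12px^2+1$. Therefore
\[
\Phi\leq iu\Big((1-x)pN+\big(\tfrac12px^2+1\big)\kappa_1\Big).
\]
Minimizing over $x$, we get $\Phi\leq ipu(n+\Theta+\kappa_1/p)$. With \eqref{eq_Phi}, $\theta'>0$ and $u<\delta/n$, this yields
\[
\theta'<\frac\delta n\Big(\Theta+\frac{\kappa_1}{p}\Big).
\]
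Since $\kappa_1\leq3n$, this contradicts \eqref{eq_choice} for large $p$.

\medskip
Both cases are impossible, so the curve $C$ does not exist.
\end{proof}

\section{Vanishing of Gopakumar--Vafa invariants}\label{sec_GV}

We pass from curves to invariants as in \cite[Section 5]{LR}. Let $P_{m,\beta}$ be the Pandharipande--Thomas invariants of $X$ \cite{PT}, and put $\PT(q,t):=1+\sum P_{m,\beta}q^mt^\beta$. The GW/PT correspondence holds for all Calabi--Yau 3-folds by Pardon \cite{Pardon}. Together with the finiteness theorem of \cite{DIW}, it gives
\begin{equation}\label{eq_GVPT}
\log\PT(q,t)=\sum_{\beta\neq0}\sum_{g\geq0}\sum_{r\geq1}n_g^\beta\,\frac{(-1)^{g-1}}{r}\big((-q)^{r/2}-(-q)^{-r/2}\big)^{2g-2}t^{r\beta}.
\end{equation}
For each $\beta$ the sum over $g$ is finite, and the term indexed by $(g,r)$ has order $r(1-g)$ in $q$.

\begin{proof}[Proof of Theorem \ref{thm_GV}]
Put $\bar B(d):=B(d)-1=\frac{1}{2n}d^2+\frac12d$. This function is superadditive.

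If $\oh_X\to F$ is a stable pair of degree $d$ with image $\oh_C$, then Theorem \ref{thm_genus} gives $\chi(F)\geq\chi(\oh_C)\geq-\bar B(d)$. So the coefficient of $t^\beta$ in $\PT(q,t)$ has order at least $-\bar B(H\cdot\beta)$ in $q$. By superadditivity, the same holds for $\log\PT(q,t)$.

We now argue by induction on $d=H\cdot\beta$. In the coefficient of $t^\beta$ in \eqref{eq_GVPT}, every non-zero term with $r\geq2$ has order at least $-r\bar B(d/r)\geq-\bar B(d)$. Hence the sum of the terms with $r=1$ also has order at least $-\bar B(d)$. If $g$ is the largest genus with $n_g^\beta\neq0$, this sum has order exactly $1-g$. Therefore $g\leq B(d)$.
\end{proof}

\end{document}
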